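\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Deformations of the Askey--Wilson System, $q$-Painlev\'e Surfaces and their del Pezzo Compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

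\begin{abstract}
The space of initial conditions of a $q$-Painlev\'e equation is the complement of a cycle of $d$ rational curves in a rational surface. We prove that when $|q|\neq1$ it is biholomorphic to the complement of the elliptic curve $\C^*/q^{\Z}$ in a weak del Pezzo surface of degree $d$. This holds for all ten multiplicative types and all values of the parameters, and every such del Pezzo pair occurs. The new algebraic structure is given by the holomorphic functions whose logarithm grows at most like the square of the logarithm of the distance to the cycle. We then construct the connection matrix of Witte's spectral equation on the Askey--Wilson lattice. For the first deformation of the Askey--Wilson weight, which is of type $E_7^{(1)}$, its entries yield explicit generators of this ring of functions. They present the monodromy surface as a double plane branched along a quartic, on which the orthogonal polynomials occupy a singular point.
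\end{abstract}

\maketitle

\section{Background and Motivation}

Witte \cite{W} attached to each semi-classical weight on the $q$-quadratic lattice a linear spectral equation and a compatible deformation. For the first extension of the Askey--Wilson weight he derived the resulting nonlinear evolution, and gave evidence that the orthogonal polynomials furnish a classical solution of the $E_7^{(1)}$ $q$-Painlev\'e system of Sakai \cite{S}. The quantity conserved by the evolution was to be a connection matrix, whose existence he conjectured. We construct a connection matrix and determine the surface on which it lives. We deduce the latter from a result about all $q$-Painlev\'e equations.

The algebraic side of the problem is now well understood. Ormerod and Rains \cite{OR} developed the deformation theory of symmetric $q$-difference systems, leaving connection matrices aside, and Rains \cite{R} has given a general theory of their moduli. Dzhamay and Knizel \cite{DK} reduced a deformation of Lax matrices of the same kind, arising from the $q$-Racah weight, to the standard $E_7^{(1)}$ equation.

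The transcendental side has been studied mainly one equation at a time, see Table \ref{tab}. Roffelsen and Stokes \cite[\S6]{RS} conjecture that a $q$-Painlev\'e equation of surface type $A_k^{(1)}$, $0\le k\le8$, corresponds to affine del Pezzo surfaces of degree $k+1$ with an elliptic curve at infinity; related conjectures appear in \cite{CMR}. The closest result is due to Bousseau, Bridgeland and Giovenzana \cite{BBG}. For generic parameters, and in all ten cases, they identify a moduli space of generalised monodromy data with such a surface. A biholomorphism with Sakai's space is stated there as an expectation \cite[\S1.6.1]{BBG}.

\begin{table}[h]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|}\hline
Equation & Result & Reference\\ \hline
$q$-P$_{\rm VI}$ & monodromy manifold is an affine Segre surface & \cite{ORS,JR6}\\ \hline
$q$-P$_{\rm IV}$ & explicit monodromy surface & \cite{JR4}\\ \hline
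all types, generic parameters & space of monodromy data is an affine del Pezzo surface & \cite{BBG}\\ \hline
all types, all parameters & Sakai's space is biholomorphic to a weak del Pezzo complement & Prop.~\ref{main}\\ \hline
\end{tabular}
\medskip
\caption{$q$-Painlev\'e equations and del Pezzo surfaces.}\label{tab}
\end{table}

Our results are as follows. Let $U=X\setminus D$ be a space of initial conditions of type $A_{d-1}^{(1)}$, with $0<|q|<1$.

(A) The holomorphic functions on $U$ with $\log|f|\le C(1+\log^2{\rm dist}(\cdot,D))$ form a finitely generated ring $R$, and $U\to\Spec R$ is a minimal resolution. It induces a symplectic biholomorphism
\[ U\cong Y\setminus E,\qquad E\cong\C^*/q^{\Z}, \]
with $Y$ a weak del Pezzo surface of degree $d$. The periods of $(Y,E)$ are Sakai's root variables modulo $q^\Z$. No genericity is assumed. This is our main result, Proposition \ref{main}.

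(B) Every weak del Pezzo pair $(Y,E)$ arises in this way, and no symplectic biholomorphism of this kind exists when $|q|=1$ (Proposition \ref{converse}). Together, (A) and (B) establish the correspondence conjectured in \cite{RS}, with the del Pezzo surface attached directly to the space of initial conditions.

(C) Under non-resonance conditions, Witte's spectral equation of any degree $M$ has a connection matrix which determines it and is preserved by the deformation (Propositions \ref{birkhoff} and \ref{preserve}).

(D) For $M=3$ this matrix yields three generators of $R$, subject to one relation $\zeta_3^2=\mathcal F(\zeta_1,\zeta_2)$ with $\mathcal F$ a quartic. Thus the map in (A) is the Riemann--Hilbert map of Witte's system (Proposition \ref{quartic}). It trivialises the $E_7^{(1)}$ dynamics and sends the orthogonal polynomials to a singular point (Propositions \ref{dynamics} and \ref{seed}).

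The proof of (A) uses no Lax pair. The scale $\log^2{\rm dist}$ was found for plurisubharmonic functions by Ueda \cite{U}, and extended to cycles by Koike \cite{K}. Our starting point is that the end of $U$ is asymptotic to a $\C^*$-bundle over $\C^*/q^\Z$. Compactifying such an end by $L^2$ estimates is an idea of Hein, Sun, Viaclovsky and Zhang \cite{HSVZ}. Their theorem assumes an asymptotically Calabi Ricci-flat metric, which is not given to us here. We use instead a rescaling argument in the manner of Donaldson and Sun \cite{DS}, which also identifies the ring $R$.

Section \ref{sec:end} describes the end of $U$, Section \ref{sec:fn} its holomorphic functions, and Section \ref{sec:dP} the compactification. Section \ref{sec:conn}, which is independent of these, treats connection matrices on the $q$-quadratic lattice. The two parts meet in Section \ref{sec:M3}.

\section{Sakai Surfaces and their Geometry at Infinity}\label{sec:end}

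\begin{definition}
A \emph{Sakai pair of degree $d$} is a smooth complex projective rational surface $X$ with a cycle $D=D_1+\dots+D_d\in|-K_X|$ of rational curves such that $D\cdot D_i=0$ for all $i$. For $d=1$, $D$ is a rational curve with one node. We put $U=X\setminus D$, and let $q\in\C^*$ be the class of $\cO(-D)|_D$ in $\Pic^0(D)\cong\C^*$. Reversing the orientation of the cycle inverts $q$.
\end{definition}

We recall some standard facts \cite{L,S,F}. There are ten deformation types: one for each $d\le9$ other than $8$, and two for $d=8$. Let $Q\subset\Pic X$ be the lattice orthogonal to all the $D_i$. It is negative semi-definite with radical $\Z\delta$, where $\delta=[D]$. For $d=8$ the generator of $Q/\Z\delta$ has square $-2$ or $-8$, according to the type. Let $\omega$ be the $2$-form with divisor $-D$ and residues $\pm1$ at the nodes. The natural map $H_2(U,\Z)\to Q$ is onto, and its kernel is generated by a torus of period $(2\pi i)^2$. Hence
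\[ \chi:Q\to\C^*,\qquad \chi(\nu)=\exp\Big(\frac1{2\pi i}\int_{\nu}\omega\Big) \]
is well defined. Up to an overall inversion it is the restriction map to $\Pic^0(D)$, and we choose the sign of $\omega$ so that $\chi(\delta)=q$. The values of $\chi$ are the root variables, and every homomorphism $Q\to\C^*$ occurs. Each step of a $q$-Painlev\'e equation is an isomorphism between two Sakai pairs.

Except in the last assertion of Proposition \ref{converse} we assume $|q|\ne1$, and orient $D$ so that $|q|<1$. Put
\[ \lambda=-\log|q|,\qquad r=-\log\|s_D\|, \]
where $s_D$ is the defining section of $\cO(D)$ and the norm is any smooth hermitian one. Near $D$ the function $r$ is comparable to $-\log{\rm dist}(\cdot,D)$.

Our model for the end of $U$ is
\[ Z=(\C^*)^2/\langle\gamma\rangle,\qquad\gamma(\xi,t)=(\xi t^d,qt). \]
This is a principal $\C^*$-bundle over $E=\C^*/q^\Z$, namely the complement of the zero section in $\mathcal L^{-1}$ for a line bundle $\mathcal L$ of degree $d$. The function
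\[ h=\log|\xi|+\frac d{2\lambda}\log|t|\,(\log|t|+\lambda) \]
is $\gamma$-invariant and has compact level sets in $Z$. The flow $\varphi_s(\xi,t)=(e^s\xi,t)$ increases $h$ by $s$. It preserves the complex structure $J_0$ and the hermitian metric $\mathfrak g=|d\log t|^2+|\partial h|^2$. We have
\begin{equation}\label{levi}
 i\partial\dbar h=\frac d{4\lambda}\,i\,d\log t\wedge d\log\bar t .
\end{equation}

\begin{proposition}\label{end}
The complement of some compact subset of $U$ is diffeomorphic to $\{h>h_0\}\subset Z$ in such a way that the following hold.
\begin{enumerate}
\item[(i)] $h=\frac d{2\lambda}r^2+O(r)$.
\item[(ii)] If $J$ is the complex structure of $U$, then $J-J_0$ and all its $\mathfrak g$-covariant derivatives are $O(e^{-c\sqrt h})$ for some $c>0$.
\item[(iii)] $|\omega|_{\mathfrak g}$ is bounded above and below by positive constants.
\end{enumerate}
\end{proposition}

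\begin{proof}
In the infinite cyclic cover of a regular neighbourhood of $D$, the cycle unfolds to a chain of $(-2)$-curves $C_j$, $j\in\Z$, with nodes $n_j=C_{j-1}\cap C_j$. Let $\tilde\gamma$ generate the deck group, and number the chain so that $\tilde\gamma C_j=C_{j-d}$.

The curve $N_j=(C_{j-1}\cup C_j)\setminus\{n_{j-1},n_{j+1}\}$ consists of two affine lines. By Siu's theorem \cite{Siu}, it has a Stein neighbourhood. Choose algebraic trivialisations of $\cO(-C_{j-1})$ and $\cO(-C_j)$ over $N_j$, and extend them by Cartan's Theorem B. This gives defining functions $x_j$ of $C_{j-1}$ and $y_j$ of $C_j$ near $N_j$. We make these choices for $0\le j<d$ and transport them by $\tilde\gamma$. The restrictions of $x_j$ and $y_{j+1}$ to $C_j$ are affine coordinates, and $C_j^2=-2$. So, after multiplying the functions successively by constants, we have along $C_j\setminus\{n_j,n_{j+1}\}$
\[ x_{j+1}=x_j^2y_j\,(1+O(y_j)),\qquad y_{j+1}=x_j^{-1}(1+O(y_j)). \]
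Set $t_j=x_jy_j$, $\xi_j=x_jt_j^{-j}$ and $\Phi_j=(\xi_j,t_j)$. Then, in the group $(\C^*)^2$,
\begin{equation}\label{trans}
 \Phi_{j+1}/\Phi_j=(1,1)+O(t_j).
\end{equation}
By construction $t_{j-d}\circ\tilde\gamma$ is a constant multiple of $t_j$, and $\xi_{j-d}\circ\tilde\gamma$ is a constant multiple of $\xi_jt_j^d$. By \eqref{trans} neither constant depends on $j$. The $t_j$ define a flat trivialisation of $\cO(-D)$ along the chain, so the first constant is $q^{\pm1}$. We choose $\tilde\gamma$ at the outset so that it is $q$. Multiplying all $t_j$ by a common constant, with the $\xi_j$ fixed, makes the second constant $1$. Thus $\Phi_{j-d}\circ\tilde\gamma=\gamma\circ\Phi_j$.

Take a $\tilde\gamma$-equivariant partition of unity $(\rho_j)$ subordinate to these charts, with $\rho_j=1$ near $n_j$. Define
\[ \Phi=\Phi_j\prod_k(\Phi_k/\Phi_j)^{\rho_k}. \]
Close to the chain this is independent of $j$, and $\Phi\circ\tilde\gamma=\gamma\circ\Phi$. So $\Phi$ descends to a smooth map from a punctured neighbourhood of $D$ to $Z$.

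It suffices to estimate $\Phi$ over compact parts of the $d$ curves $N_0,\dots,N_{d-1}$. There $\log(\Phi/\Phi_j)$ is $t_j$ times a smooth function. It therefore remains $O(t_j)$ under any number of differentiations with respect to $\log\xi_j$, $\log t_j$ and their conjugates. Also $\log|t|=-r+O(1)$ and $\log|\xi|=O(r)$, which gives (i). The coframes $(d\log t,d\log\xi)$ and $(d\log t,2\partial h)$ differ by a unipotent matrix with entries linear in $\log|t|$. Passing from one to the other costs only powers of $r$, which gives (ii). Since $\omega=\pm(1+O(t_j))\,d\log\xi_j\wedge d\log t_j$, we also get (iii).

Finally, $\Phi$ is a local diffeomorphism near $D$, and $h\circ\Phi$ tends to infinity exactly as one approaches $D$. For large $h_0$ the map $\{h\circ\Phi>h_0\}\to\{h>h_0\}$ is therefore a finite covering. Every component of the source approaches $D$, and $D$ has connected punctured neighbourhoods, so the source is connected. The fundamental group of the target is generated by $\pi_1((\C^*)^2)$ and $\gamma$. These classes are realised by the two loops at a node and by a loop following the cycle. Hence the covering has degree one.
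\end{proof}

From now on we identify the two ends. By (ii), $\varphi_s^*J\to J_0$ in $C^\infty_{\rm loc}(Z)$ as $s\to\infty$. Interior elliptic estimates for $\dbar=\dbar_J$ therefore hold with uniform constants on the cylinders $|h-s|<1$. In particular, a locally bounded sequence of $\varphi_{s_n}^*J$-holomorphic functions, with $s_n\to\infty$, has a subsequence converging in $C^\infty_{\rm loc}$ to a $J_0$-holomorphic function.

\section{Holomorphic Functions of Finite Order}\label{sec:fn}

Let $S_m$ be the space of holomorphic functions on $Z$ of the form $\xi^m\theta(t)$. The condition on $\theta$ is $\theta(qt)=t^{-dm}\theta(t)$, and $S_m=H^0(E,\mathcal L^m)$. So $S_m=0$ for $m<0$, $S_0=\C$, and $\dim S_m=dm$ for $m>0$. Put $S=\bigoplus_mS_m$. Any holomorphic function $g$ on $Z$ has a Laurent expansion $g=\sum g_k$ with $g_k\in S_k$, and Cauchy's inequality reads
\begin{equation}\label{cauchy}
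 e^{ks}\max_{h=0}|g_k|\le\max_{h=s}|g| .
\end{equation}

\begin{definition}
For $m\ge0$, let $R_m$ be the space of holomorphic functions $f$ on $U$ such that
\[ \limsup_{r\to\infty}\frac{\log|f|}{r^2}\le\frac{md}{2\lambda}. \]
Put $R=\bigcup_mR_m$ and $R_{-1}=0$.
\end{definition}

The filtered ring $R$ depends only on $(X,D)$. By Proposition \ref{end}(i), $f\in R_m$ means $\log|f|\le(m+o(1))h$.

We shall use the $L^2$ existence theorem in the following form \cite[VIII.5.2, VIII.6.1]{D}. Let $w$ be a smooth plurisubharmonic exhaustion of a K\"ahler surface with a nowhere vanishing holomorphic $2$-form $\omega$. Let $a$ be a smooth $\dbar$-closed $(0,1)$-form supported where $w$ is strictly plurisubharmonic. Then $\dbar u=a$ has a solution with
\[ \int|u|^2e^{-w}\omega\wedge\bar\omega\le\int|a|^2_{i\partial\dbar w}\,e^{-w}\omega\wedge\bar\omega, \]
provided that the right side is finite.

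\begin{lemma}\label{exist}
For every $g\in S_m$, $m\geq1$, there is a holomorphic function $f$ on $U$ with $f=g+o(e^{mh})$.
\end{lemma}

\begin{proof}
Put $w_0=2mh-\log h$. For the structure $J_0$,
\[ i\partial\dbar w_0=(2m-h^{-1})\,i\partial\dbar h+h^{-2}\,i\partial h\wedge\dbar h . \]
By \eqref{levi} this is at least a constant times $h^{-2}\mathfrak g$ for large $h$. Replacing $J_0$ by $J$ changes it by $O(e^{-c\sqrt h})$, so the same bound holds for $J$. Compose $w_0$ with a smooth convex non-decreasing function that is constant up to a sufficiently large argument and is eventually the identity. We obtain a plurisubharmonic exhaustion $w$ of $U$ which equals $w_0$ for $h\ge h_1$.

Let $\varrho$ be a cut-off function that vanishes for $h\le h_1$ and equals $1$ for $h\ge h_1+1$. Put $a=\dbar(\varrho g)$. Then $a$ and its derivatives are $O(e^{mh-c\sqrt h})$. Hence
\[ \int|a|^2_{i\partial\dbar w}\,e^{-w}\omega\wedge\bar\omega\le C\int^\infty h^3e^{-2c\sqrt h}\,dh<\infty . \]
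So there is $u$ with $\dbar u=a$ and $\int|u|^2he^{-2mh}\omega\wedge\bar\omega<\infty$ over the end. The $L^2$ norm of $u$ on $|h-s|<1$ is thus $o(e^{ms})$, and interior estimates give $u=o(e^{mh})$. Take $f=\varrho g-u$.
\end{proof}

\begin{lemma}\label{gap}
Let $m\ge0$ be an integer and $m<\mu<m+1$. The holomorphic functions on $U$ that are $o(e^{\mu h})$ form a space of dimension at most $\nu_m:=\dim(S_0\oplus\dots\oplus S_m)$.
\end{lemma}

\begin{proof}
Choose $\nu_m$ points $z_i$ on the real hypersurface $h=0$ of $Z$ such that no non-zero element of $S_0\oplus\dots\oplus S_m$ vanishes at all of them. If the lemma fails, then for each large $n$ there is a non-zero $f_n=o(e^{\mu h})$ vanishing at all the points $\varphi_n(z_i)$.

The function $|f_n|e^{-\mu h}$ attains its maximum over $\{h\ge n\}$ at a point of some level $s_n\ge n$. Normalise $f_n$ to have modulus $1$ at that point. Applying the maximum principle on the compact set $U\setminus\{h>n\}$, we get
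\[ |f_n\circ\varphi_{s_n}|\le e^{\mu\max(h,\,n-s_n)},\qquad\max_{h=0}|f_n\circ\varphi_{s_n}|=1 . \]
A subsequence converges to a non-zero holomorphic function $g$ on $Z$. We may assume that $s_n-n$ has a limit $a\in[0,\infty]$.

If $a=\infty$, then $|g|\le e^{\mu h}$ on all of $Z$. As $\mu$ is not an integer, \eqref{cauchy} with $s\to\pm\infty$ gives $g=0$. If $a<\infty$, then \eqref{cauchy} shows that $g\circ\varphi_{-a}$ lies in $S_0\oplus\dots\oplus S_m$. It vanishes at all the $z_i$, so again $g=0$. Both cases are contradictory.
\end{proof}

\begin{corollary}\label{gr}
Each $f\in R_m$ has a unique symbol $g\in S_m$ such that $f=g+o(e^{mh})$. The symbols define an isomorphism of graded rings $\bigoplus_mR_m/R_{m-1}\cong S$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{exist} to bases of $S_1,\dots,S_m$. Together with the constant $1$, this gives $\nu_m$ linearly independent elements of $R_m$. By Lemma \ref{gap} they span $R_m$. Thus symbols exist, and the symbol map is onto $S_m$ with kernel $R_{m-1}$. It is clearly multiplicative.
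\end{proof}

\section{The del Pezzo Compactification}\label{sec:dP}

A \emph{weak del Pezzo pair} of degree $d$ is a smooth projective surface $Y$ with $-K_Y$ nef and $K_Y^2=d>0$, together with a smooth curve $E\in|-K_Y|$. The lattice $E^\perp\subset\Pic Y$ is negative definite. The \emph{period map} of the pair is the restriction map $E^\perp\to\Pic^0(E)$.

\begin{proposition}\label{main}
Let $(X,D)$ be any Sakai pair of degree $d$ with $|q|<1$.
\begin{enumerate}
\item[(i)] The ring $R$ is finitely generated, and $\dim R_m=1+dm(m+1)/2$. The surface $\cM=\Spec R$ has at most du Val singularities. The evaluation map $\pi:U\to\cM$ is its minimal resolution, and contracts exactly the $(-2)$-curves contained in $U$.
\item[(ii)] There is a weak del Pezzo pair $(Y,E)$ of degree $d$, with $E=\C^*/q^\Z$, and a biholomorphism $U\cong Y\setminus E$. Under it $R_m=H^0(Y,\cO(mE))$, and $\omega$ becomes a rational $2$-form with divisor $-E$.
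\item[(iii)] The biholomorphism induces an isometry $Q/\Z\delta\cong E^\perp$, under which the period map of $(Y,E)$ is $\chi$ modulo $q^\Z$.
\item[(iv)] Every isomorphism of Sakai pairs, in particular every step of a $q$-Painlev\'e equation, induces an algebraic isomorphism of the corresponding pairs $(Y,E)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Since $\mathcal L$ is ample, $S$ has homogeneous generators $g_1,\dots,g_k$ of positive degrees $m_i$. They embed $Z$ in $\C^k$ with image $\Spec S\setminus\{0\}$. Choose $f_i\in R_{m_i}$ with symbols $g_i$. By Corollary \ref{gr} the $f_i$ generate $R$, and $\dim R_m$ is as stated. As $R$ is a domain, $\cM\subset\C^k$ is an irreducible surface, and $\pi=(f_1,\dots,f_k)$. Moreover
\begin{equation}\label{rescale}
 e^{-m_is}f_i\circ\varphi_s\longrightarrow g_i\quad\text{in }C^\infty_{\rm loc}(Z)\text{ as }s\to\infty .
\end{equation}
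Hence $\max_i|f_i|^{1/m_i}$ is comparable to $e^h$ on the end, and $\pi$ is proper.

Suppose that $\pi(p_n)=\pi(p_n')$ with $p_n\ne p_n'$ and $h(p_n)\to\infty$. Then $h(p_n')-h(p_n)$ is bounded. After translation by $\varphi_{-h(p_n)}$, both sequences lie in a compact subset of $Z$. On such a set a $C^1$-small perturbation of an embedding is injective, so \eqref{rescale} gives a contradiction. Thus the fibre of $\pi$ through any point outside a compact set is that single point. By Remmert's theorem $\pi(U)$ is a closed analytic surface in $\cM$, so it is all of $\cM$. Therefore $\pi$ is a proper bimeromorphic map.

An element of the fraction field of $R$ that is integral over $R$ is a meromorphic function on $U$. Its monic equation shows that it is locally bounded, hence holomorphic, and that it is $O(e^{Ch})$. So it belongs to $R$. Thus $\cM$ is normal and $\pi$ is a resolution. Since $\cM$ is affine, $\pi$ contracts every compact curve in $U$. An irreducible contracted curve $C$ has $C^2<0$ and $K_U\cdot C=0$, so it is a $(-2)$-curve. Hence the resolution is minimal and the singularities are du Val.

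(ii) Let $\widehat R=\bigoplus_mR_mT^m$ and $\overline\cM=\Proj\widehat R$. Since $\widehat R/T\widehat R=S$, we have $\overline\cM=\cM\cup E$. The divisor $T=0$ in $\Spec\widehat R$ is smooth away from the vertex, and $\C^*$ acts freely on this smooth part, which is $Z$. So $\overline\cM$ is smooth along $E$, and $E$ is an ample Cartier divisor with normal bundle $\mathcal L$. Let $Y$ be the minimal resolution of $\overline\cM$. By (i) and the uniqueness of minimal resolutions, $Y\setminus E\cong U$. An element of $R_m\setminus R_{m-1}$ has a pole of order exactly $m$ along $E$. Hence $R_m=H^0(Y,\cO(mE))$.

Fix $e\in E$. Choose $f_0,f_1\in R_3$ and $f_2\in R_4$ with the following properties: the symbols $g_0$ and $g_2$ do not vanish over $e$, and $g_1/g_0$ is a local coordinate on $E$ at $e$. Then $f_0/f_2$ and $f_1/f_0$ are local coordinates on $Y$ at $e$, the first being an equation of $E$. By \eqref{rescale}, the form $d\log(f_0/f_2)\wedge d(f_1/f_0)$ is asymptotic near $e$ to $d\log(g_0/g_2)\wedge d(g_1/g_0)$. The latter is $\varphi_s$-invariant and non-zero over $e$. By Proposition \ref{end}(iii), the ratio of $\omega$ to the former is bounded above and below near $e$. So $\omega$ has a simple pole along $E$ and no zeros. Thus $-K_Y=E$ is nef, with square $\deg\mathcal L=d$.

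(iii) The homology sequence of $(Y,U)$ gives
\[ 0\to H_1(E,\Z)\to H_2(U,\Z)\to E^\perp\to0, \]
where the first map takes a loop to the tube around it. As $E^\perp$ is definite, $H_1(E,\Z)$ is the radical of the intersection form of $U$. Computed from $(X,D)$, the same radical is the preimage of $\Z\delta$, and the quotient by it is $Q/\Z\delta$. This gives the isometry. It also shows that the period lattice of ${\rm Res}_E\,\omega$ is
\begin{equation}\label{lattice}
 2\pi i\,\Z+\Z\log q .
\end{equation}
By the residue formula, for $\nu\in E^\perp$ the number $\frac1{2\pi i}\int_\nu\omega$ is, up to an overall sign, the Abel--Jacobi integral of $\nu|_E$ modulo this lattice (compare \cite{L}). Exponentiating gives the claim.

(iv) An isomorphism of pairs changes $r$ by a bounded function, so it preserves each $R_m$. It therefore induces an isomorphism of the graded rings $\widehat R$ that respects $T$.
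\end{proof}

\begin{proposition}\label{converse}
Let $|q|<1$. Every weak del Pezzo pair $(Y',E')$ with $E'\cong\C^*/q^\Z$ arises from a Sakai pair with this value of $q$. On the other hand, if a Sakai pair has $|q|=1$, then no biholomorphism from $U$ to a weak del Pezzo complement $Y\setminus E$ takes $\omega$ to a form with divisor $-E$.
\end{proposition}

\begin{proof}
The lattice $E'^\perp$ depends only on $d$, except that for $d=8$ it is $\langle-2\rangle$ or $\langle-8\rangle$. By Proposition \ref{main}(iii) there is therefore a type of Sakai pair with $Q/\Z\delta\cong E'^\perp$. Lift the period map of $(Y',E')$ to a homomorphism $\chi:Q\to\C^*$ with $\chi(\delta)=q$, and take a Sakai pair with these root variables. We obtain a pair $(Y,E)$, an isomorphism $E\cong E'$, and an isometry $\iota:E^\perp\to E'^\perp$ compatible with the periods.

It remains to apply the usual Torelli argument. For $d\le7$ the discriminant group of $E^\perp$ is $\Z/d$, whose only isometries are $\pm1$. For $d\ge8$ the lattice has rank at most one. So one of $\pm\iota$ extends to an isometry of Picard groups preserving $K$. The sign can be absorbed by an inversion of $E$. Reflections in $(-2)$-curves do not change the periods. After composing with such reflections, we may assume that $\iota$ matches bases $H,e_1,\dots,e_{9-d}$ coming from blow-downs to $\PP^2$ \cite{Dem}. The periods of $H-3e_1$ and of the $e_i-e_1$ determine the plane cubic and the blown-up points up to projective equivalence. Hence $(Y,E)\cong(Y',E')$. For $\PP^1\times\PP^1$ and $\mathbb F_2$ there is no such blow-down, but the single period is the difference of the two pencils of degree two on $E$ (zero for $\mathbb F_2$), and it again determines the pair.

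For the last assertion, such a biholomorphism would make \eqref{lattice} the period lattice of a holomorphic differential on $E$. This is impossible when $\log q$ is purely imaginary.
\end{proof}

\section{Connection Data on the $q$-Quadratic Lattice}\label{sec:conn}

Fix $q^{1/2}$, and write $x=z+z^{-1}$ (twice the variable $x$ of \cite{W}) and $\bar f(z)=f(1/z)$. Let $b_1,\dots,b_{2M},\kappa_1,\kappa_2\in\C^*$ satisfy $\kappa_1\kappa_2=\sigma:=\prod_jb_j$. Put
\[ \Omega(z)=z^{-M}\prod_{j=1}^{2M}(1-b_jz),\qquad\Lambda=\diag(\kappa_1,\kappa_2). \]

\begin{definition}
A \emph{spectral matrix} is a $2\times2$ Laurent polynomial $A(z)=\sum_{|k|\le M}A_kz^k$ such that
\[ A_M=\Lambda,\qquad\bar A=\adj A,\qquad\det A=\Omega\bar\Omega,\qquad A(\pm1)=\Omega(\pm1)I . \]
Its spectral equation is $\Omega(z)\,\mathbf y(q^{1/2}z)=A(z)\,\mathbf y(q^{-1/2}z)$.
\end{definition}

Witte's matrix $A_n^*$ is of this form, with $\Omega=W+\Delta yV$, $b_j=q^{-1/2}a_j$, $\kappa_1=q^n\sigma$ and $\kappa_2=q^{-n}$. Its spectral equation is solved by the vector $(p_n,p_{n-1})^T$ of orthogonal polynomials \cite[\S\S4, 7.2]{W}. We allow arbitrary $\kappa_2$, and impose the non-resonance conditions
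\begin{equation}\label{nonres}
 \kappa_1/\kappa_2\notin q^\Z,\qquad b_jb_k\notin q^\Z\ \text{ for all }j,k,\qquad b_j/b_k\notin q^\Z\ \text{ for }j\ne k .
\end{equation}

In \cite{W} it was proposed to compare local solutions at the two branch points $z=\pm1$. We use instead the fixed points $z=0,\infty$ of the shift, which are exchanged by $z\mapsto1/z$. The methods of Birkhoff \cite{B} and of Jimbo and Sakai \cite{JS} then apply.

Let $\cV_k(\kappa)$ be the $k$-dimensional space of holomorphic functions on $\C^*$ with $c(q^{-1/2}z)=\kappa z^kc(q^{1/2}z)$. Put
\[ \vartheta(z)=(q^{1/2}z,q^{1/2}/z;q)_\infty,\qquad\Theta(z)=\prod_j\vartheta(z/b_j). \]
We have $\bar\vartheta=\vartheta$ and $\vartheta(qz)=-q^{-1/2}z^{-1}\vartheta(z)$.

\begin{proposition}\label{birkhoff}
Let $A$ be a spectral matrix.
\begin{enumerate}
\item[(i)] There is a unique $\Psi=(\psi_1,\psi_2)$, holomorphic at $\infty$ with $\Psi(\infty)=I$, such that
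\begin{equation}\label{psi}
 z^M\Psi(q^{1/2}z)\Lambda=A(z)\Psi(q^{-1/2}z).
\end{equation}
It is entire in $1/z$ and holomorphic in the coefficients of $A$, and $\det\Psi=\prod_j(q^{1/2}b_j^{\pm1}/z;q)_\infty$.
\item[(ii)] The matrix $C$ with entries $c_{ij}=\det(\bar\psi_i,\psi_j)$ satisfies
\[ c_{ij}\in\cV_{2M}(\kappa_j/\kappa_i),\qquad\bar c_{ij}=-c_{ji},\qquad\det C=\Theta\bar\Theta . \]
The values $c_{12}(\pm1)$ and $c_{12}(\pm q^{1/2})$ do not depend on $A$.
\item[(iii)] $C$ determines $A$. Conjugating $A$ by $\diag(1,a)$ multiplies $c_{11}$ by $a$ and $c_{22}$ by $a^{-1}$, and fixes $c_{12}$.
\item[(iv)] If all the $A_k$ have norm at most $\rho\ge2$, then $\log|c_{ij}|\le\lambda^{-1}\log^2\rho+O(\log\rho)$, uniformly on compact subsets of $\C^*$.
\end{enumerate}
\end{proposition}

We call $P=C/\Theta$ the \emph{connection matrix}.

\begin{proof}
(i) For $\Psi=\sum_{k\geq0}\Psi_kz^{-k}$, equation \eqref{psi} reads
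\[ \Psi_k\Lambda-q^k\Lambda\Psi_k=\sum_{j=1}^{2M}q^{k-j/2}A_{M-j}\Psi_{k-j}. \]
Since $\kappa_1/\kappa_2\notin q^\Z$, this determines each column of $\Psi_k$ uniquely. It also gives
\[ \|\Psi_k\|\le C|q|^k\max_{1\le j\le2M}\|\Psi_{k-j}\|, \]
with $C$ uniform for bounded coefficients. So the series is entire in $1/z$. Only $A_M=\Lambda$ has been used so far. The stated product satisfies the determinant of \eqref{psi} and equals $1$ at $\infty$, so it is $\det\Psi$.

(ii) Apply \eqref{psi} at $1/z$ and at $z$, and use $\det((\adj A)u,v)=\det(u,Av)$. This gives
\[ c_{ij}(q^{-1/2}z)=\frac{z^M}{\kappa_i}\det\big(\psi_i(q^{-1/2}/z),A(z)\psi_j(q^{-1/2}z)\big)=\frac{\kappa_j}{\kappa_i}z^{2M}c_{ij}(q^{1/2}z). \]
The symmetry is clear, and $\det C=\det\bar\Psi\det\Psi=\Theta\bar\Theta$. We have $c_{12}(\pm1)=\det\Psi(\pm1)$. By \eqref{psi} at $z=\pm1$, we also have $c_{12}(\pm q^{1/2})=(\pm1)^M\kappa_2^{-1}\Omega(\pm1)\det\Psi(\pm q^{-1/2})$.

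(iii) If $A$ and $A'$ have the same $C$, then $G=\Psi'\Psi^{-1}$ satisfies $\bar G=G$. Its poles lie among the points $q^{k+1/2}b_j^{\pm1}$, $k\ge0$, and also among their reciprocals. These two sets are disjoint by \eqref{nonres}. So $G$ is holomorphic on $\PP^1$, whence $G=I$ and $A'=A$. The second claim holds because $\Psi$ is conjugated along with $A$.

(iv) As a polynomial in $\rho/z$, the matrix $z^{-M}A(z)$ has bounded coefficients. By the proof of (i), $\Psi$ is bounded on $|z|\ge\rho$, independently of $A$ and $\rho$. For $|z|$ bounded below, \eqref{psi} gives $\|\Psi(qz)\|\le C(1+\rho/|z|)\|\Psi(z)\|$. A fixed compact set is reached from $|z|\geq\rho$ in $\lambda^{-1}\log\rho+O(1)$ steps, and the $k$-th step multiplies the norm by $O(e^{k\lambda})$. Hence $\log\|\Psi\|\le(2\lambda)^{-1}\log^2\rho+O(\log\rho)$ there.
\end{proof}

We turn to the deformation. Write $b,b'$ for the last two of the $b_j$, and let a hat denote the replacement $(b,b')\mapsto(qb,b'/q)$. The compatibility relation of \cite[\S\S6, 7.3]{W} is
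\begin{equation}\label{compat}
 \hat A(z)B(q^{-1/2}z)=\frac{(1-qb/z)(1-b'z/q)}{(1-b/z)(1-b'z)}\,B(q^{1/2}z)A(z).
\end{equation}
Here $B$ is linear in $x$ with diagonal leading coefficient, and $\det B$ vanishes at $z=w:=q^{1/2}b$ and at $z=w':=q^{1/2}/b'$. After a diagonal conjugation of $\hat A$ we may take $B=xI-B_0$. The residues of \eqref{compat} give
\begin{equation}\label{res}
 B(w)A(b)=0,\qquad B(w')A(1/b')=0 .
\end{equation}

\begin{proposition}\label{preserve}
If $A(b)$ and $A(1/b')$ have rank one and distinct images, then \eqref{res} determines $B$, and \eqref{compat} defines a spectral matrix $\hat A$ for the shifted parameters. Whenever \eqref{compat} holds with $B$ as above,
\[ \hat C=\frac{b'}{qb}\,C,\qquad\hat P=P . \]
\end{proposition}

\begin{proof}
Conditions \eqref{res} prescribe two independent eigenvectors of $B_0$ and their eigenvalues. Solving \eqref{compat} gives
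\[ \hat A(z)={\rm const}\cdot\frac{B(q^{1/2}z)A(z)\adj B(q^{-1/2}z)}{(x-b-1/b)(x-b'-1/b')} . \]
The numerator is sent to its adjugate by $z\mapsto1/z$. It vanishes at $b$ and $1/b'$, hence also at $1/b$ and $b'$. So $\hat A$ is a Laurent polynomial with the required symmetry. Its leading coefficient, its determinant and its values at $\pm1$ are read off from \eqref{compat}.

By \eqref{compat}, the matrix
\[ \frac{z^{-1}B(z)\Psi(z)}{(1-w/z)(1-w'/z)} \]
satisfies \eqref{psi} for $\hat A$, and it equals $I$ at $\infty$. So it is $\hat\Psi$. Since $\det B=(x-w-1/w)(x-w'-1/w')$, we get $\hat c_{ij}=c_{ij}/(ww')$, and $ww'=qb/b'$. The functional equation of $\vartheta$ gives $\hat\Theta/\Theta=b'/(qb)$ as well.
\end{proof}

\section{The $M=3$ Case and the Quartic Double Plane}\label{sec:M3}

Now let $M=3$. Besides \eqref{nonres} we assume that $\kappa_2\ne1$ and $q\kappa_1\ne1$. For $A_n^*$ with $n\ge1$, these two conditions follow from \eqref{nonres}.

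\subsection{Spectral Structure}
Put $\Delta=z-z^{-1}$. The diagonal entries of a spectral matrix have the form $A_{11}=\Omega+\Delta p$ and $A_{22}=\bar A_{11}$, where $p$ is a Laurent polynomial of degree at most two. The off-diagonal entries are $\Delta$ times polynomials of degree at most one in $x$. We have
\[ A_{11}A_{22}-\Omega\bar\Omega=\Delta^2\Pi(x),\qquad\Pi=\frac{p\bar\Omega-\bar p\Omega}{\Delta}-p\bar p . \]
The conditions $A_3=\Lambda$ and $\deg_x\Pi\le2$ amount to
\begin{equation}\label{p}
 p=p^0+\alpha(\kappa_1z+\kappa_2z^{-1})+\beta,\qquad\alpha,\beta\in\C .
\end{equation}
Here $p^0$ is a fixed Laurent polynomial whose extreme terms are $(\kappa_1-\sigma)z^2$ and $(1-\kappa_2)z^{-2}$.

Let $(s,y)\in\C^2$ with $N:=y^2-sy+1\ne0$. We determine $\alpha$ and $\beta$ by
\begin{equation}\label{cong}
 p(z)\equiv\frac{\Omega(z)}{z^{-1}-y}\equiv\frac{\Omega(z)(z-y)}{N}\pmod{x-s}.
\end{equation}
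There is a unique solution because $\kappa_1\ne\kappa_2$, and $N\alpha$, $N\beta$ are polynomials in $s,y$. Substitution shows that $\Pi(s)=0$. Thus
\[ A_{12}=\Delta\,(x-s),\qquad A_{21}=\Delta\,\Pi/(x-s) \]
complete a spectral matrix $A(s,y)$. If $s=l+l^{-1}$, then $A_{11}(l)=\Omega(l)(y-l)/(y-l^{-1})$. So $s$ is twice the zero $\lambda_n$ of \cite{W}, and $y$ is a M\"obius transform of $A_{11}(l)$, which is the variable $\mathfrak z_+$ there. For general $s$, both coordinates are recovered rationally from the diagonal conjugacy class of $A(s,y)$.

Let $X$ be the blow-up of the projective $(s,y)$-plane at the following nine points:
\begin{itemize}
\item the six points $(b_j+b_j^{-1},b_j)$ of the conic $N=0$;
\item the three points of the line at infinity at which $k:=1-s/y$ equals $1$, $1/\kappa_2$ and $1/(q\kappa_1)$.
\end{itemize}
Call the exceptional curves $e_1,\dots,e_9$, in this order, and let $H$ be the class of a line. The proper transforms of the conic and the line form a cycle $D$, and $(X,D)$ is a Sakai pair of degree $2$, that is, of symmetry type $E_7^{(1)}$. Its $2$-form is $\omega=\pm\,ds\wedge dy/N$.

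Two points $y_1,y_2$ of the conic and a point $k$ of the line are collinear exactly when $y_1y_2k=1$. So multiplication of these coordinates identifies $\Pic^0(D)$ with $\C^*$. The product over the nine points is $\sigma/(q\kappa_1\kappa_2)=q^{-1}$, so the parameter of the pair is our $q$. The classes
\[ e_j-e_{j+1}\ (1\le j\le5),\qquad H-e_1-e_2-e_7,\qquad e_7-e_8,\qquad e_7-e_9 \]
form a basis of $Q$. Up to inversion, their root variables are
\begin{equation}\label{rootvar}
 b_j/b_{j+1},\qquad b_1b_2,\qquad\kappa_2,\qquad q\kappa_1 .
\end{equation}

\begin{lemma}\label{regular}
The functions $\alpha$ and $\beta$ are regular on $U\setminus e_9$, and have at most simple poles along the conic.
\end{lemma}

\begin{proof}
On $N=0$ we have $\Omega(z)(z-y)\equiv\Omega(1/y)(z-y)$ modulo $x-s$. This vanishes at $y=b_j$. So $N\alpha$ and $N\beta$ vanish at the first six points, which gives regularity along $e_1,\dots,e_6$ away from $D$. Along $e_7\setminus D$ the coordinate $s$ is finite and $y=\infty$, and \eqref{cong} is bounded.

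Near a point of $e_8\setminus D$ we have $s\to\infty$ and $1-s/y=1/\kappa_2+O(1/s)$. Take $l\sim s$. Then \eqref{cong} gives
\[ p(l)=(\kappa_1-\sigma)l^2+O(l),\qquad p(1/l)=(1-\kappa_2)l^2+O(l). \]
Comparing with \eqref{p}, we find $\alpha=O(1)$ and $\beta=O(s)$. Now $\Pi$ depends on $\beta$ through the terms $\beta\big((\kappa_2-\kappa_1)x^2+O(x)\big)-\beta^2$, and its other terms have bounded coefficients. So $\Pi(s)=0$ gives $(\kappa_2-\kappa_1)\beta s^2=O(s^2)$. Hence $\beta$ is bounded.
\end{proof}

The curve $e_9$ is reached by a gauge transformation, which is essentially the three-term recurrence. Let a prime denote the replacement $(\kappa_1,\kappa_2)\mapsto(\kappa_2/q,\,q\kappa_1)$. It preserves our assumptions and the surface $X$, and it exchanges $e_8$ with $e_9$.

\begin{lemma}\label{gauge}
The matrices $A(s,y)$ and $A'(s,y)$ satisfy $c'_{12}=z^{-2}\bar c_{12}$ and $c'_{22}\otimes c'_{11}=c_{11}\otimes c_{22}$.
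\end{lemma}

\begin{proof}
Let $G=\left(\begin{smallmatrix}1&0\\g_1x+g_0&1\end{smallmatrix}\right)$ with $g_1=q^{1/2}\kappa_1-q^{-1/2}\kappa_2$, which is non-zero. Consider $G(q^{1/2}z)A(z)G(q^{-1/2}z)^{-1}$. It has the same symmetry, determinant, values at $\pm1$ and $(1,2)$ entry as $A$. Its $(1,1)$ entry differs from $A_{11}$ by a multiple of $A_{12}$, so \eqref{cong} persists. The leading coefficients of its diagonal entries are $\kappa_1'$ and $\kappa_2'$. The coefficient of $z^5$ in the product of these entries is affine in $g_0$, with slope $\kappa_1'-\kappa_2'\ne0$. So there is a choice of $g_0$ for which \eqref{p} holds with the primed parameters, and the matrix is then $A'(s,y)$.

Uniqueness of the columns in Proposition \ref{birkhoff}(i) gives $\psi_2'=(g_1z)^{-1}G\psi_1$. Applied to the inverse transformation, it gives $\psi_1'=-g_1zG\psi_2$. Since $\bar G=G$ and $\det G=1$, the formulae follow.
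\end{proof}

\subsection{Connection Structure}
The function $\varepsilon(z)=z^{-1}(z^2,q/z^2;q)_\infty$ lies in $\cV_4(1)$ and satisfies $\bar\varepsilon=-\varepsilon$. Its zeros are simple and lie at $\pm1,\pm q^{1/2}$ modulo $q^\Z$. If $c\in\cV_{2k}(1)$ and $\bar c=-c$, then $c$ vanishes at these points, so it is divisible by $\varepsilon$. The space $\cV_2(1)$ has the basis
\[ u_i=\sum_{k\equiv i\ (2)}q^{k^2/4}z^k,\qquad i=0,1, \]
and $\bar u_i=u_i$. It follows that $u_0^2,u_0u_1,u_1^2$ is a basis of the symmetric part of $\cV_4(1)$.

Fix a basis $\eta_1,\eta_2$ of $\cV_2(\kappa_2/\kappa_1)$, and a reference matrix $A^0=A(s_0,y_0)$. We mark the data of $A^0$ by a superscript $0$. By Proposition \ref{birkhoff}(ii), any spectral matrix has
\[ c_{11}=\varepsilon u,\qquad c_{22}=\varepsilon v,\qquad c_{12}=c_{12}^0+\varepsilon\eta,\qquad\eta=\zeta_1\eta_1+\zeta_2\eta_2, \]
with $u,v\in\cV_2(1)$ and $\zeta_1,\zeta_2\in\C$. Put $\zeta_3=\det(u,v)$, computed in the basis $u_0,u_1$. The three numbers $\zeta_i$ are invariant under diagonal conjugation.

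The identity $\det C=\Theta\bar\Theta$ becomes
\[ uv=u^0v^0+\frac{c_{12}^0\bar\eta-\bar c_{12}^0\eta}{\varepsilon}+\eta\bar\eta=:F_0u_0^2+F_1u_0u_1+F_2u_1^2 . \]
This defines quadratic polynomials $F_i(\zeta_1,\zeta_2)$. Taking the discriminant gives
\begin{equation}\label{surface}
 \zeta_3^2=\mathcal F(\zeta_1,\zeta_2),\qquad\mathcal F=F_1^2-4F_0F_2 .
\end{equation}
The part $\mathcal F_4$ of degree four comes from $\eta\bar\eta$, so it does not depend on the $b_j$. Note that $\zeta=(\zeta_1,\zeta_2,\zeta_3)$ determines $c_{12}$ and $u\otimes v$. When $uv\ne0$, it therefore determines $A$ up to diagonal conjugation.

\begin{proposition}\label{quartic}
The functions $\zeta_i(s,y)$ extend holomorphically to $U$. They satisfy $\zeta_1,\zeta_2\in R_1$ and $\zeta_3\in R_2$, and
\[ R=\C[\zeta_1,\zeta_2,\zeta_3]/(\zeta_3^2-\mathcal F). \]
Hence the map $\zeta$ from $U$ to the surface \eqref{surface} is proper and onto, and is the minimal resolution of that surface. The curve $\zeta_3^2=\mathcal F_4$ at infinity is $\C^*/q^\Z$.
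\end{proposition}

\begin{proof}
Put $\rho=2+|\alpha|+|\beta|$. The diagonal entries of $A(s,y)$ have coefficients $O(\rho)$, and $A_{12}A_{21}$ has coefficients $O(\rho^2)$. For Laurent polynomials of bounded degree, the norm of a product is comparable to the product of the norms. So after a diagonal conjugation all the coefficients of $A$ are $O(\rho)$. Proposition \ref{birkhoff}(iv) then gives
\begin{equation}\label{growth}
 \log\max(|\zeta_1|,|\zeta_2|,|\zeta_3|^{1/2})\le\lambda^{-1}\log^2\rho+O(\log\rho).
\end{equation}
By Lemma \ref{gauge}, the same bound holds with $\rho'$ in place of $\rho$.

By Lemma \ref{regular}, the rational functions $\alpha,\beta$ have poles only on $D\cup e_9$, and $\alpha',\beta'$ have poles only on $D\cup e_8$. As $e_8$ and $e_9$ are disjoint and $X$ is compact, $\min(\rho,\rho')\le Ce^{Cr}$. Therefore the $\zeta_i$ are locally bounded on $U$. They extend holomorphically, and they belong to $R$.

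To find their degrees, restrict them to a small disc transverse to the conic at a general point. On it $\rho=O(e^r)$. Also $h=\lambda^{-1}r^2+O(r)$, because $d=2$. So \eqref{growth} gives $\log|\zeta_i|\le h+O(\sqrt h)$ on the disc, for $i=1,2$. Suppose that $\zeta_i\in R_m\setminus R_{m-1}$, with symbol $\xi^m\theta(t)$. The disc contains points with $t=q^nt_0(1+o(1))$, $n\to\infty$, where $\theta(t_0)\ne0$. Along these points $|\zeta_i|$ is comparable to $e^{mh}$. Hence $m\le1$. Equation \eqref{surface} then gives $\zeta_3\in R_2$.

Next we show that $uv$ does not vanish for all $(s,y)$. If it did, one of $u,v$ would vanish identically, and $c_{12}\bar c_{12}=\Theta\bar\Theta$. This equation and the prescribed value $c_{12}(1)$ leave only finitely many possibilities for $c_{12}$, so $c_{12}$ would be independent of $(s,y)$. By Proposition \ref{birkhoff}(iii), a general point $(s,y)$ would then be determined by a vector of $\cV_2(1)$ up to scale. This is impossible for a two-dimensional family. It follows that $\zeta$ is injective on a dense open subset of $U$.

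In particular $1,\zeta_1,\zeta_2$ are linearly independent, so they form a basis of $R_1$. Thus $(\zeta_1,\zeta_2)$ is the anticanonical map of $Y$, which has degree two. Since $\zeta$ is generically injective, $\zeta_3$ is not a rational function of $\zeta_1,\zeta_2$. It therefore completes the six monomials of degree at most two in $\zeta_1,\zeta_2$ to a basis of the seven-dimensional space $R_2$. For $d=2$ the ring $S$ is generated in degrees one and two. So the $\zeta_i$ generate $R$, and \eqref{surface} generates their relations. The remaining assertions are those of Proposition \ref{main}.
\end{proof}

\subsection{Deformation Structure}
Take $(b,b')=(b_5,b_6)$. The hypothesis of Proposition \ref{preserve} holds for general $(s,y)$. Indeed, for $s=b_6+b_6^{-1}$ and general $y$ we have $A_{12}(1/b_6)=0\ne A_{22}(1/b_6)$, while $A_{12}(b_5)\ne0$. The same proposition gives
\begin{equation}\label{affine}
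 \hat\zeta_i=\frac{b_6}{qb_5}\,\zeta_i+{\rm const}\quad(i=1,2),\qquad\hat\zeta_3=\Big(\frac{b_6}{qb_5}\Big)^2\zeta_3 .
\end{equation}
The constants come only from the choice of reference matrices. So \eqref{affine} is an isomorphism $\mathcal T:\cM\to\hat\cM$, and it extends to the pairs $(Y,E)$. For general $(s,y)$, the matrix $\hat A$ is thus diagonally conjugate to some $\hat A(\hat s,\hat y)$. This defines Witte's evolution $(s,y)\mapsto(\hat s,\hat y)$ as a rational map.

On the other hand, by \eqref{rootvar}, Sakai's translation along the root $\pm(e_5-e_6)$ is an isomorphism $\tau:(X,D)\to(\hat X,\hat D)$. It is a birational transformation of the plane that depends rationally on the parameters \cite{S}. An identification of the following kind was obtained in \cite{DK} by an explicit change of variables. Here it follows from rigidity, and comes with a complete set of first integrals.

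\begin{proposition}\label{dynamics}
Witte's evolution is the $E_7^{(1)}$ $q$-Painlev\'e map $\tau$, and $\hat\zeta\circ\tau=\mathcal T\circ\zeta$.
\end{proposition}

\begin{proof}
The form $\varpi=d\zeta_1\wedge d\zeta_2/\zeta_3$ has divisor $-E$ on $Y$, so $\varpi=c\,\omega$ for some constant $c$. The residue of $\varpi$ along $E$ depends only on $\mathcal F_4$. The residue of $\omega$ has the period lattice \eqref{lattice}. So for fixed $q,\kappa_1,\kappa_2$, the constant $c$ takes only finitely many values. It is continuous in the $b_j$, which range over a connected set. Hence $\hat c=c$. By \eqref{affine} the map $\mathcal T$ preserves $\varpi$, and therefore it preserves $\omega$. The map $\tau$ also preserves $\omega$, whose sign is fixed by $\chi(\delta)=q$.

By Proposition \ref{main}(iv), $\tau^{-1}\mathcal T$ is an automorphism of $(Y,E)$. It preserves $\omega$, and hence the period map. Suppose that $b_1,\dots,b_6,\kappa_2,q$ are multiplicatively independent. By \eqref{rootvar} and Proposition \ref{main}(iii), the period map is then injective. So $Y$ has no $(-2)$-curves, and the automorphism acts trivially on $\Pic Y$. It descends to an automorphism of $\PP^2$ fixing seven points in general position, so it is the identity.

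The two maps therefore agree for a Zariski dense set of parameters. Both are rational in $s,y$ and the parameters, so they agree identically. The relation $\hat\zeta\circ\tau=\mathcal T\circ\zeta$ extends by continuity.
\end{proof}

\subsection{Seed Solution}

\begin{proposition}\label{seed}
Let $A=A_n^*$, $n\ge1$, be the spectral matrix of an orthogonal polynomial system satisfying \eqref{nonres}. Then
\[ P_{11}=0,\qquad P_{12}=z^{2n}, \]
and $\zeta(A)$ is a singular point of the surface \eqref{surface}. Consequently, whenever $A$ is diagonally conjugate to some $A(s,y)$, the point $(s,y)$ lies on a $(-2)$-curve of $U$.
\end{proposition}

\begin{proof}
Put $\mathfrak e(z)=\prod_j(q^{1/2}/(b_jz);q)_\infty$. Then $\sigma z^3\,\mathfrak e(q^{1/2}z)=\Omega(z)\,\mathfrak e(q^{-1/2}z)$. Since $\kappa_1=q^n\sigma$, the spectral equation shows that $\psi_1$ is a constant multiple of $z^{-n}\mathfrak e(z)\,(p_n,p_{n-1})^T$. The polynomials depend only on $x$, so $\bar\psi_1=z^{2n}(\bar{\mathfrak e}/\mathfrak e)\,\psi_1$. Hence
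\[ c_{11}=0,\qquad c_{12}=z^{2n}(\bar{\mathfrak e}/\mathfrak e)\det\Psi=z^{2n}\Theta . \]
Thus $u=0$, and $\zeta_3=F_0=F_1=F_2=0$ at $\zeta(A)$. Both sides of \eqref{surface} vanish to second order there, so the point is singular. By Propositions \ref{quartic} and \ref{main}(i), its fibre in $U$ is a union of $(-2)$-curves.
\end{proof}

The $(-2)$-curves of $U$ are the loci of the classical solutions in Sakai's theory. Propositions \ref{dynamics} and \ref{seed} therefore place the deformed Askey--Wilson polynomials among the classical $E_7^{(1)}$ solutions, as asserted in \cite{W}.

Two questions are left open. First, Proposition \ref{main} has no restriction on the type or the parameters, but we have identified $\pi$ with the connection map of a linear problem only for Witte's system, and only under the assumptions of this section. We have not compared it with the monodromy constructions of \cite{JR6,JR4,BBG}. Second, Section \ref{sec:conn} applies for every $M$, but for $M>3$ the spectral matrices depend on $2M-4$ variables, and we have not determined their Riemann--Hilbert map globally.

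\end{document}
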